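\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{definition}[lem]{Definition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\dR}{\mathrm{dR}}

\begin{document}
\title[Injectivity and torsion-freeness]{Injectivity and torsion-freeness for proper morphisms of rigid-analytic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
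We prove Koll\'ar's injectivity, torsion-freeness and vanishing theorems, in their log canonical form, for arbitrary proper morphisms of rigid-analytic varieties over a $p$-adic field. No projectivity or K\"ahler hypothesis is needed, although torsion-freeness fails for general proper maps of complex manifolds. The proof uses Hodge theory only on one fibre at a time.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $f:X\to Y$ be a surjective morphism of complex projective varieties, with $X$ smooth. Koll\'ar, \cite{Kollar1}, proved that the sheaves $R^if_\ast\omega_X$ are torsion-free and satisfy Kodaira vanishing. These results were extended to K\"ahler morphisms by Takegoshi, \cite{Takegoshi}, and to log canonical pairs by Ambro, \cite{Ambro1}, \cite{Ambro2}, and Fujino, \cite{Fujino}. Over the complex numbers, properness alone is not enough. Nakamura, \cite{Nakamura}, found smooth proper families over a disc in which the geometric genus jumps, and for such a family $R^1f_\ast\omega_X$ has torsion.

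In rigid geometry, theorems of this kind were obtained by Murayama, \cite{Murayama1}, \cite{Murayama2}. He proves them for excellent schemes and transfers them by GAGA, which covers morphisms that are algebraic locally on the base, such as projective ones. We show here that they hold for all proper morphisms.

Fix a complete discretely valued extension $K$ of $\Q_p$ with perfect residue field. All rigid spaces are separated and defined over $K$. Our main result is the following injectivity theorem.

\begin{thm}\label{ThmInj} Let $f:X\to Y$ be a proper morphism of rigid spaces, with $X$ smooth. Let $\Delta$ be an effective $\Q$-divisor such that $(X,\Delta)$ is log canonical, and let $L$ be a line bundle such that $L-K_X-\Delta$ is semiample over $Y$. Then for every effective divisor $D$ with $\Supp D\subset\Supp\Delta$, and all $i\geq 0$, the map
\[
R^if_\ast L\to R^if_\ast L(D)
\]
is injective.
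\end{thm}

Here, a class in $\Pic(X)\otimes\Q$ is semiample over $Y$ if, locally on $Y$, a positive multiple of it is the class of a globally generated line bundle. We write $\sim_\Q$ for equality in $\Pic\otimes\Q$.

Call $(X,\Delta)$ an snc pair if $X$ is smooth and $\Delta$ has simple normal crossing support and coefficients in $[0,1]$. Its strata are the connected components of $X$, and the connected components of the intersections of components of $\lfloor\Delta\rfloor$.

\begin{thm}\label{ThmTF} Let $f:X\to Y$ be a proper morphism of rigid spaces, let $(X,\Delta)$ be an snc pair, and let $L$ be a line bundle on $X$.
\begin{enumerate}
\item[(i)] Assume that $Y$ is affinoid and that $L-K_X-\Delta$ is semiample over $Y$. Then every associated prime of the $\OO(Y)$-module $H^i(X,L)$ is the kernel of $\OO(Y)\to\OO(V)$ for some stratum $V$.
\item[(ii)] Let $g:Y\to Z$ be proper, and assume that $L\sim_\Q K_X+\Delta+f^\ast A$ for a $g$-ample $\Q$-line bundle $A$. Then $R^jg_\ast R^if_\ast L=0$ for all $j>0$ and $i\geq 0$.
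\end{enumerate}
\end{thm}

For $\Delta=0$, this gives Koll\'ar's theorem in its original form.

\begin{cor}\label{CorKollar} Let $f:X\to Y$ be a proper surjective morphism of rigid spaces, with $X$ smooth and connected and $Y$ reduced. Then $R^if_\ast\omega_X$ is torsion-free for all $i$, and vanishes for $i>\dim X-\dim Y$. If $Y$ is projective and $A$ is an ample line bundle, then $H^j(Y,A\otimes R^if_\ast\omega_X)=0$ for $j>0$.
\end{cor}

The fibres of $f$ may be Hopf surfaces, or have no nonconstant meromorphic functions, and nothing is assumed about formal models. As an application, we get an extension theorem of Ohsawa--Takegoshi type, Theorem \ref{ThmExt}. It has the following consequence.

\begin{cor}\label{CorPluri} Let $f:X\to S$ be a proper smooth morphism with geometrically connected fibres to a smooth connected curve, and let $s\in S$ be a classical point.
\begin{enumerate}
\item[(i)] A pluricanonical form on $X_s$ extends to a neighbourhood of $X_s$ as soon as one of its positive powers does.
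\item[(ii)] Assume that $X_s$ has Kodaira dimension $0$, and that $f_\ast\omega_{X/S}^{m_0}\neq 0$ for some $m_0\geq 1$. Then each plurigenus of the fibres is constant near $s$.
\end{enumerate}
\end{cor}

We do not prove invariance of plurigenera in general. Nor do we claim the splitting of $Rf_\ast\omega_X$ that is established for projective varieties in \cite{Kollar2}.

The difference from complex geometry comes from Scholze's de Rham comparison theorem, \cite{Scholze}. It implies that the Hodge--de Rham spectral sequence of every proper smooth rigid space degenerates. When $X$ is proper and $Y$ is projective, one can combine such degeneration with the method of Esnault and Viehweg, \cite{EV}. The difficulty is the local case. The algebraic proofs begin by compactifying $f$, and a proper morphism over an affinoid need not extend to a morphism of proper spaces.

Let us explain how we avoid compactifications. Take a class $\xi\in H^i(X,L)$ which is nonzero at a point $y\in Y$, and blow up so that the fibre over $y$ is a divisor $F$. We filter $L$ by the order of vanishing along $F$, allowing rational orders. By the theorem on formal functions, $\xi$ has a leading term, which is a cohomology class on a reduced proper divisor $E\subset F$.

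Now $\OO(-F)$ is globally generated. Therefore the step of the filtration that carries the leading term is again an adjoint bundle, with $E$ in its boundary. We test the leading term against a class that is Serre dual to it. On a cyclic cover, the test class comes from de Rham cohomology, which does not see infinitesimal thickenings. Thus it can be lifted to any order, and made to vanish to any order along the rest of the boundary. The pairing then shows that $\xi$ stays nonzero when one allows poles along $\Delta$.

Lifting coherent classes through topological ones is an idea of Du Bois and Jarraud, \cite{DuBoisJarraud}. It was used to prove local injectivity statements by Kov\'acs and Schwede, \cite{KovacsSchwede}. The cyclic covers are those of \cite{Kollar1} and \cite{EV}, and the passage from Theorem \ref{ThmInj} to Theorem \ref{ThmTF} follows \cite{Kollar1} and \cite{Ambro1}.

Section \ref{SecHodge} contains the Hodge theory. In Section \ref{SecBoundary}, we prove injectivity for classes that live on a proper part of the boundary. Theorem \ref{ThmInj} is proved in Section \ref{SecLeading}, and the other results are deduced in Section \ref{SecAppl}. The facts from rigid geometry that we use, including our normalization of Serre duality, are stated in Section \ref{SecMisc}.

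\section{Hodge theory near a proper divisor}\label{SecHodge}

In this section, $X$ is smooth and quasicompact of pure dimension $d$. We fix reduced divisors $P=\sum P_a$ and $Q=\sum Q_b$ without common components, such that $P+Q$ has simple normal crossings. We assume that $P$ is proper over $K$. No such assumption is made on $X$ or $Q$.

\begin{definition} For an effective divisor $E$ supported on $P+Q$, let
\[
\mathcal{I}^\bullet(E)=\Omega_X^\bullet(\log E_\red)(-E)\subset\Omega_X^\bullet\ .
\]
\end{definition}

This is a subcomplex of the de Rham complex, and $\mathcal{I}^\bullet(E')\subset\mathcal{I}^\bullet(E)$ for $E'\geq E$. The following lemma is standard, cf. \cite{EV}.

\begin{lem}\label{LemEuler} Let $\Theta$ be a simple normal crossing divisor, let $E$ be any divisor supported on $\Theta$, and let $T$ be a component of $\Theta$ whose coefficient $e$ in $E$ is nonzero. Then
\[
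\Omega_X^\bullet(\log\Theta)(-E-T)\to\Omega_X^\bullet(\log\Theta)(-E)
\]
is a quasiisomorphism.
\end{lem}

\begin{proof} Locally, choose \'etale coordinates in which the components of $\Theta$ are coordinate hyperplanes and $T=\{x=0\}$. Contraction with $x\partial_x$ preserves both complexes. On the quotient, the Lie derivative along $x\partial_x$ is multiplication by $e$. By Cartan's formula, multiplication by $e$ is homotopic to zero on the quotient, which is therefore acyclic.
\end{proof}

We now recall the input from $p$-adic Hodge theory. Let $C$ be the completed algebraic closure of $K$, and let $Z$ be proper and smooth over $K$. Scholze proves that the natural maps of sheaves on the pro-\'etale site induce filtered quasiisomorphisms
\begin{equation}\label{EqComp}
R\Gamma(Z_{\bar K},\hat{\Z}_p)\otimes_{\Z_p}B_\dR\to R\Gamma(Z_{\bar K},\OO\B_\dR\otimes\Omega_Z^\bullet)\leftarrow R\Gamma(Z,\Omega_Z^\bullet)\otimes_KB_\dR\ ;
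\end{equation}
see \cite{Scholze}, Corollary 6.13, and Theorems 7.11 and 8.4 together with their proofs. On the left, the filtration comes from $B_\dR$ alone. In particular, the Hodge--de Rham spectral sequence of $Z$ degenerates. The maps of sheaves are functorial in $Z$, so we can apply \eqref{EqComp} to a diagram of spaces. Results of this kind for arbitrary proper rigid spaces are due to Guo, \cite{Guo}.

\begin{prop}\label{PropDegen} For all $j$, the projection to degree zero induces a surjection
\[
\mathbb{H}^j(X,\mathcal{I}^\bullet(Q)/\mathcal{I}^\bullet(P+Q))\to H^j(X,\OO(-Q)/\OO(-P-Q))\ .
\]
\end{prop}

\begin{proof} For any simple normal crossing divisor $\Theta=\sum\Theta_a$, the sequence
\[
0\to\Omega_X^q(\log\Theta)(-\Theta)\to\Omega_X^q\to\bigoplus_a\Omega^q_{\Theta_a}\to\bigoplus_{a<b}\Omega^q_{\Theta_a\cap\Theta_b}\to\ldots
\]
is exact. Indeed, by \'etale base change it suffices to check this for coordinate hyperplanes in affine space, where it can be checked on monomials.

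For sets of indices $I\neq\emptyset$ and $J$, put
\[
Z_{I,J}=\bigcap_{a\in I}P_a\cap\bigcap_{b\in J}Q_b\ .
\]
These spaces are smooth, and they are proper because $I\neq\emptyset$. Let $\mathcal{C}$ be the total complex of the $\Omega^\bullet_{Z_{I,J}}$, placed in \v{C}ech degree $|I|+|J|-1$, and filter it by the degree of forms. Comparing the exact sequences for $\Theta=Q$ and $\Theta=P+Q$, we get a filtered quasiisomorphism
\[
\mathcal{I}^\bullet(Q)/\mathcal{I}^\bullet(P+Q)\to\mathcal{C}\ .
\]

Let $V$ be the total complex formed in the same way from the complexes $R\Gamma((Z_{I,J})_{\bar K},\hat{\Z}_p)[\frac1p]$. Taking total complexes in \eqref{EqComp} gives an isomorphism
\[
R\Gamma(X,\mathcal{C})\otimes_KB_\dR\cong V\otimes_{\Q_p}B_\dR
\]
in the filtered derived category. Forgetting the filtration, we find that $\dim_K\mathbb{H}^j(X,\mathcal{C})=\dim_{\Q_p}H^j(V)$. Passing to $\gr^0$, we find that
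\[
\bigoplus_q\mathbb{H}^j(X,\gr^q\mathcal{C})\otimes_KC(-q)\cong H^j(V)\otimes_{\Q_p}C\ .
\]
All these spaces are finite-dimensional. Hence the spectral sequence of the filtered complex $\mathcal{C}$ degenerates at $E_1$. In particular, $\mathbb{H}^j(X,\mathcal{C})$ surjects onto $\mathbb{H}^j(X,\gr^0\mathcal{C})$.
\end{proof}

\begin{cor}\label{CorLift} For all $n\geq 1$ and all $j$, the map
\[
H^j(X,\OO(-nQ)/\OO(-nP-nQ))\to H^j(X,\OO(-Q)/\OO(-P-Q))
\]
is surjective.
\end{cor}

\begin{proof} By Lemma \ref{LemEuler}, the map
\[
\mathcal{I}^\bullet(nQ)/\mathcal{I}^\bullet(nP+nQ)\to\mathcal{I}^\bullet(Q)/\mathcal{I}^\bullet(P+Q)
\]
is a quasiisomorphism. So the surjection of Proposition \ref{PropDegen} factors through the map in question.
\end{proof}

We also need one statement about forms with poles.

\begin{lem}\label{LemTop} For all $n\geq 1$, the map
\[
H^{d-1}(X,\omega_X(P)/\omega_X)\to H^{d-1}(X,\omega_X(nP)/\omega_X)
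\]
is injective.
\end{lem}

\begin{proof} Put $\mathcal{P}_n^\bullet=\Omega_X^\bullet(\log P)((n-1)P)/\Omega_X^\bullet$, so that $\mathcal{P}_n^d=\omega_X(nP)/\omega_X$. By Lemma \ref{LemEuler}, the map $\mathcal{P}_1^\bullet\to\mathcal{P}_n^\bullet$ is a quasiisomorphism. It is therefore enough to show that
\[
H^{d-1}(X,\mathcal{P}_1^d)\to\mathbb{H}^{2d-1}(X,\mathcal{P}_1^\bullet)
\]
is injective. Sheaves supported on $P$ have no cohomology in degrees $\geq d$. Thus the kernel of this map is the image of the differential $H^{d-1}(X,\mathcal{P}_1^{d-1})\to H^{d-1}(X,\mathcal{P}_1^d)$.

Consider the subcomplex $\mathcal{W}^\bullet\subset\mathcal{P}_1^\bullet$ of forms with at most one logarithmic factor. The residue identifies it with $\bigoplus_a\Omega^\bullet_{P_a}[-1]$, and the quotient is supported in dimension $\leq d-2$. Hence $H^{d-1}(X,\mathcal{W}^{d-1})$ surjects onto $H^{d-1}(X,\mathcal{P}_1^{d-1})$. But
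\[
d:H^{d-1}(P_a,\Omega_{P_a}^{d-2})\to H^{d-1}(P_a,\Omega_{P_a}^{d-1})
\]
is zero, as the Hodge--de Rham spectral sequence of $P_a$ degenerates.
\end{proof}

\section{Classes on a proper part of the boundary}\label{SecBoundary}

The following proposition is the heart of the argument.

\begin{prop}\label{PropKey} Let $(X,\Delta)$ be a quasicompact snc pair, and let $L$ be a line bundle with $L\sim_\Q K_X+\Delta$. Write $\Delta_\red=S+B$, where $S$ and $B$ are reduced divisors and $S$ is proper over $K$. Let $E$ be the sum of the components of $S$ that have coefficient $1$ in $\Delta$. Then for all $n\geq 0$ and all $i$, the map
\begin{equation}\label{EqKey}
H^i(X,L/L(-E))\to H^i(X,L(nS+nB)/L(nB-E))
\end{equation}
is injective.
\end{prop}

We may assume that $X$ has pure dimension $d$. Put $M=L\otimes\omega_X^{-1}$, and choose $N\geq 1$ and a section $s$ of $M^N$ with divisor $N\Delta$. Extracting an $N$-th root of $s$ gives a finite flat cover of degree $N$, which is \'etale outside $S+B$. By resolving this cover, we get a proper morphism
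\[
\pi:X'\to X
\]
with the following properties. The space $X'$ is smooth of pure dimension $d$, and $\pi$ is finite \'etale of degree $N$ outside $S+B$. The preimage of $S+B$ is a simple normal crossing divisor. Finally, there is a section $u$ of $\pi^\ast M$ with $\dv(u)=\pi^\ast\Delta$.

Let $Q=(\pi^\ast B)_\red$, and let $P$ be the sum of the remaining components of $\pi^\ast(S+B)$. Thus the exceptional divisors over $S\cap B$ are put into $Q$. Each component of $P$ maps into $S$, so $P$ is proper, and the results of Section \ref{SecHodge} apply to $(X',P,Q)$.

\begin{lem}\label{LemOrders} Fix $n\geq 0$. For all sufficiently large $m$, the following hold.
\begin{enumerate}
\item[(i)] The map $\mu\mapsto\pi^\ast\mu/u$ sends
\[\begin{aligned}
L&\ \text{ into }\ \omega_{X'}(P+Q)\ , & L(-E)&\ \text{ into }\ \omega_{X'}(Q)\ ,\\
L(nS+nB)&\ \text{ into }\ \omega_{X'}(mP+mQ)\ , & L(nB-E)&\ \text{ into }\ \omega_{X'}(mQ)\ .
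\end{aligned}\]
\item[(ii)] The map $\varphi\mapsto u\,\pi^\ast\varphi$ sends $M^{-1}(E)$ into $\OO_{X'}(-Q)$, and $M^{-1}$ into $\OO_{X'}(-P-Q)$.
\item[(iii)] Pullback of forms sends $\omega_X(E)$ into $\omega_{X'}(P)$.
\end{enumerate}
\end{lem}

\begin{proof} Logarithmic forms pull back to logarithmic forms, so
\begin{equation}\label{EqLog}
K_{X'/X}+P+Q\geq\pi^\ast(S+B)\ .
\end{equation}
Note also that $\pi^\ast\Delta=\dv(u)$ has integral coefficients.

(i) For a local section $\mu$ of $L$, inequality \eqref{EqLog} gives
\[
\dv(\pi^\ast\mu/u)\geq\pi^\ast(S+B-\Delta)-P-Q\geq-P-Q\ .
\]
If $\mu$ is a section of $L(-E)$, we may replace $S+B-\Delta$ by $S+B-\Delta+E$. This effective divisor has a positive coefficient along every component of $S$, and its pullback is integral. So its pullback is $\geq P$, which gives the second assertion. The last two assertions follow, because $\pi^\ast S$ is supported on $P+Q$ and $\pi^\ast B$ is supported on $Q$.

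(ii) The divisor $\pi^\ast(\Delta-E)$ is integral and effective, and its support contains $Q$. Similarly, $\pi^\ast\Delta\geq P+Q$.

(iii) By \eqref{EqLog}, we have $K_{X'/X}-\pi^\ast E\geq\pi^\ast B-P-Q\geq-P$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropKey}] Assume that $\mu\neq 0$ lies in the kernel of \eqref{EqKey}. Write $\omega_E=\omega_X(E)/\omega_X$, so that $\omega_E\otimes L^{-1}=M^{-1}(E)/M^{-1}$. By Serre duality on $E$, Proposition \ref{PropDuality} (i), there is a class
\[
\varphi\in H^{d-1-i}(X,M^{-1}(E)/M^{-1})
\]
such that the cup product $\mu\varphi\in H^{d-1}(X,\omega_E)$ has trace $t_E(\mu\varphi)\neq 0$. Lemma \ref{LemOrders} gives classes
\[\begin{aligned}
\mu'=\pi^\ast\mu/u&\in H^i(X',\omega_{X'}(P+Q)/\omega_{X'}(Q))\ ,\\
\varphi'=u\,\pi^\ast\varphi&\in H^{d-1-i}(X',\OO(-Q)/\OO(-P-Q))\ .
\end{aligned}\]
Their product is $\pi^\ast(\mu\varphi)\in H^{d-1}(X',\omega_P)$. By Proposition \ref{PropDuality} (ii), its trace is $Nt_E(\mu\varphi)$, so it is nonzero. By Lemma \ref{LemTop}, the image of $\mu'\varphi'$ in $H^{d-1}(X',\omega_{X'}(mP)/\omega_{X'})$ is nonzero for every $m\geq 1$.

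On the other hand, let $m$ be as in Lemma \ref{LemOrders}. As $\mu$ lies in the kernel of \eqref{EqKey}, part (i) of that lemma shows that $\mu'$ has image $\mu'_m=0$ in
\[
H^i(X',\omega_{X'}(mP+mQ)/\omega_{X'}(mQ))\ .
\]
By Corollary \ref{CorLift}, the class $\varphi'$ lifts to some
\[
\varphi'_m\in H^{d-1-i}(X',\OO(-mQ)/\OO(-mP-mQ))\ .
\]
All our pairings are given by multiplying a form with a function. Hence the image of $\mu'\varphi'$ in $H^{d-1}(X',\omega_{X'}(mP)/\omega_{X'})$ is $\mu'_m\varphi'_m=0$, a contradiction.
\end{proof}

\section{Leading terms along a fibre}\label{SecLeading}

In this section, we prove Theorem \ref{ThmInj}. We may assume that $Y$ is affinoid, and that a positive multiple of $L-K_X-\Delta$ is the class of a globally generated line bundle. Suppose that
\[
\xi\in\ker\big(H^i(X,L)\to H^i(X,L(D))\big)
\]
is nonzero. Choose a classical point $y\in Y$, with maximal ideal $\mm\subset\OO(Y)$, such that $\xi$ is nonzero in the localization at $\mm$.

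\begin{lem}\label{LemReduction} In order to reach a contradiction, we may assume that $\mm\OO_X=\OO(-F)$ for an effective divisor $F$, that $F+\Delta$ has simple normal crossing support, and that $\Delta$ has coefficients in $[0,1]$.
\end{lem}

\begin{proof} First, replace $X$ and $Y$ by their products with the closed unit disc, and $y$ by $(y,0)$. Restriction to the zero section shows that the pullback of $\xi$ is still nonzero at this point. Now the fibre over $y$ is nowhere dense in $X$.

Choose a composite $\rho:X_1\to X$ of blow-ups in smooth centres which is a log resolution of both $\Delta$ and $\mm\OO_X$. Define
\[
G=\lceil\rho^\ast\Delta\rceil-(\rho^\ast\Delta)_\red\ ,\quad \Delta_1=\rho^\ast\Delta-G\ ,\quad L_1=\rho^\ast L(K_{X_1/X}-G)\ .
\]
Then $\Delta_1$ has coefficients in $[0,1]$ and the same support as $\rho^\ast\Delta$, and
\[
L_1-K_{X_1}-\Delta_1=\rho^\ast(L-K_X-\Delta)\ .
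\]
As $(X,\Delta)$ is log canonical, every coefficient of $\rho^\ast\Delta-K_{X_1/X}$ is at most $1$. Hence $0\leq G\leq K_{X_1/X}$. We get maps
\[
L\to R\rho_\ast L_1\to R\rho_\ast\big(\rho^\ast L(K_{X_1/X})\big)\ ,
\]
whose composite is an isomorphism because $R\rho_\ast\omega_{X_1}=\omega_X$. Thus $H^i(X,L)$ is a direct summand of the $\OO(Y)$-module $H^i(X_1,L_1)$. The image of $\xi$ is therefore nonzero at $y$. It maps to zero in $H^i(X_1,L_1(\rho^\ast D))$, and $\Supp\rho^\ast D\subset\Supp\Delta_1$.
\end{proof}

From now on, we are in the situation of the lemma. Note that $F$ is proper over $K$, and that $\OO(-F)$ is globally generated. Write $\Delta=\Delta^v+\Delta^h$, where $\Delta^v$ collects the components that lie in $F$. For a real number $a\geq 0$, set
\[
L_a=L(-\lfloor\Delta^v+aF\rfloor)\subset L\ .
\]
This filtration is decreasing and right-continuous, and its jumps form a discrete set of rational numbers.

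By the theorem on formal functions, $\xi$ has nonzero image in $H^i(X,L/\mm^bL)$ for some integer $b$. As $L_b\subset\mm^bL$, there is a smallest $a\geq 0$ for which the image of $\xi$ in $H^i(X,L/L_a)$ is nonzero. This $a$ is rational. Put
\[
G=\begin{cases}0&\text{if }a=0\ ,\\ \lceil\Delta^v+aF\rceil-F_\red&\text{if }a>0\ ,\end{cases}\qquad L'=L(-G)\ .
\]
For $a>0$, we have $L'=L_{a-\epsilon}$ for small $\epsilon>0$. In both cases, $L_a\subset L'\subset L$, and $\xi$ maps to zero in $H^i(X,L/L')$. So the image of $\xi$ in $H^i(X,L/L_a)$ comes from a class
\[
0\neq\mu\in H^i(X,L'/L_a)\ .
\]
This is the leading term of $\xi$.

Next, we write $L'$ as an adjoint bundle. Since $a\geq 0$, there is an integer $r\geq 1$ such that $r(L-K_X-\Delta-aF)$ is the class of a globally generated line bundle. Extending $K$ by a finite extension changes none of the properties of $\xi$, $\mu$ and $F$ used below. So by Proposition \ref{PropBertini}, we can find a smooth divisor
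\[
H\sim_\Q r(L-K_X-\Delta-aF)\ ,
\]
possibly empty, which is transversal to all intersections of components of $F+\Delta$. Define
\[
\Delta'=(\Delta^v+aF-G)+\Delta^h+\tfrac1rH\ .
\]
Then $(X,\Delta')$ is an snc pair, and $L'\sim_\Q K_X+\Delta'$.

Let $S=(\Delta^v+aF-G)_\red$ and $B=\Delta^h_\red+H$. Explicitly, $S=\Delta^v_\red$ if $a=0$, and $S=F_\red$ if $a>0$. In both cases, $S$ is proper, $G$ is supported on $S$, and $D$ is supported on $S+B$. The part of $S$ which has coefficient $1$ in $\Delta'$ is
\[
E=\lfloor\Delta^v+aF\rfloor-G\ ,
\]
so that $L'(-E)=L_a$.

Choose $n$ so large that $L(D)\subset L'(nS+nB)$, and put
\[
\mathcal{G}=L'(nS+nB)/L_a(nB)\ .
\]
By Proposition \ref{PropKey}, the image of $\mu$ in $H^i(X,\mathcal{G})$ is nonzero. The map $L\to\mathcal{G}$ factors through $L/L_a$, so this image is also the image of $\xi$. But $L\to\mathcal{G}$ factors through $L(D)$ as well, and $\xi$ vanishes in $H^i(X,L(D))$. This contradiction proves Theorem \ref{ThmInj}.\hfill$\Box$

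\section{Applications}\label{SecAppl}

We begin with the form of Theorem \ref{ThmInj} that gives torsion-freeness.

\begin{lem}\label{LemNZD} In the situation of Theorem \ref{ThmTF} {\rm (i)}, let $h\in\OO(Y)$ be a function that does not vanish identically on any stratum. Then $h$ is not a zero-divisor on $H^i(X,L)$.
\end{lem}

\begin{proof} Let $D=\dv(f^\ast h)$, and take a log resolution $\rho:X_1\to X$ of $\Delta+D$. A prime divisor with coefficient $1$ in $\rho^\ast\Delta-K_{X_1/X}$ maps onto a stratum, so it does not occur in $\rho^\ast D$. Hence $(X,\Delta+\epsilon D)$ is log canonical for small rational $\epsilon>0$. As $D$ is principal, Theorem \ref{ThmInj} applies to this pair, and shows that $H^i(X,L)\to H^i(X,L(D))$ is injective. Under the isomorphism $L(D)\cong L$, this map is multiplication by $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmTF}] (i) For a stratum $V$, let $\pp_V$ be the kernel of $\OO(Y)\to\OO(V)$. It is a prime ideal, as $V$ is smooth and connected. Let $\pp$ be an associated prime of $H^i(X,L)$. Choose $h\notin\pp$ which lies in every $\pp_V$ that is not contained in $\pp$, and a classical point $y$ in the zero locus of $\pp$ with $h(y)\neq 0$. Let $Y'\subset Y$ be the rational subset where $|h|\geq|h(y)|$, and let $X'=f^{-1}(Y')$. Then every stratum $V$ that meets $X'$ satisfies $\pp_V\subset\pp$.

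By flatness, the nonzero module $\OO(Y')/\pp\OO(Y')$ embeds into $H^i(X',L)$. By Lemma \ref{LemNZD}, every element of $\pp\OO(Y')$ vanishes on some stratum of $X'$. By prime avoidance, there is one stratum of $X'$ on which they all vanish. It is open in a stratum $V$ of $X$, whence $\pp\subset\pp_V$. Therefore $\pp=\pp_V$.

(ii) We may assume that $Z$ is affinoid, and we argue by induction on $\dim X$, starting from the empty space. Put $\mathcal{F}^i=R^if_\ast L$. Choose a globally generated ample line bundle $A'\sim_\Q mA$ such that
\begin{equation}\label{EqSerre}
H^j(Y,\mathcal{F}^i\otimes A')=0\quad\text{for all }j>0\text{ and all }i\ .
\end{equation}
After a finite extension of $K$, Proposition \ref{PropBertini} gives a section of $A'$ whose pullback cuts out a smooth divisor $H\subset X$ transversal to all intersections of components of $\Delta$. The class $L-K_X-\Delta-\frac1mH$ is trivial in $\Pic(X)\otimes\Q$. So Theorem \ref{ThmInj} applies, with $D=H$, both to $f$ and to $g\circ f$.

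Applied to $f$, it gives exact sequences
\[
0\to\mathcal{F}^i\to\mathcal{F}^i\otimes A'\to R^if_\ast(L(H)|_H)\to 0\ .
\]
Since $L(H)|_H\sim_\Q K_H+\Delta|_H+f^\ast A$, the last term has no higher cohomology by induction. With \eqref{EqSerre}, this shows that $H^j(Y,\mathcal{F}^i)=0$ for $j\geq 2$. Hence the Leray spectral sequence identifies $H^1(Y,\mathcal{F}^i)$ with the kernel of
\[
H^{i+1}(X,L)\to H^0(Y,\mathcal{F}^{i+1})\ .
\]
This kernel maps to zero in $H^{i+1}(X,L(H))=H^0(Y,\mathcal{F}^{i+1}\otimes A')$. By Theorem \ref{ThmInj} for $g\circ f$, it vanishes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorKollar}] The space $Y$ is irreducible, and $f$ has rank $\dim Y$ on a dense Zariski open subset of $X$. So for any affinoid open $U\subset Y$, each connected component of $f^{-1}(U)$ maps onto an irreducible component of $U$. By Theorem \ref{ThmTF} (i), all associated primes of $(R^if_\ast\omega_X)(U)$ are minimal primes of $\OO(U)$, which is torsion-freeness.

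Over a dense Zariski open subset of $Y$, the fibres have dimension $\dim X-\dim Y$. There, $R^if_\ast\omega_X$ vanishes for $i>\dim X-\dim Y$ by the theorem on formal functions. Being torsion-free, it then vanishes everywhere. The last statement is Theorem \ref{ThmTF} (ii) for $L=\omega_X\otimes f^\ast A$.
\end{proof}

For an effective $\Q$-divisor $B$ on a smooth quasicompact space $T$, define the multiplier ideal as usual by $\mathcal{J}(T,B)=\rho_\ast\OO(K_{T_1/T}-\lfloor\rho^\ast B\rfloor)$, where $\rho:T_1\to T$ is any log resolution.

\begin{thm}\label{ThmExt} Let $X$ be smooth and proper over an affinoid $Y$, in the sense that $X$ is smooth over $K$ and $f:X\to Y$ is proper. Let $t\in\OO(Y)$ be a function that vanishes on no component of $X$, and let $T\leq\dv(f^\ast t)$ be a smooth divisor. Let $M$ be a line bundle with $M\sim_\Q B$, where $B$ is effective and contains no component of $T$. Then every global section of
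\[
\omega_T\otimes M|_T\otimes\mathcal{J}(T,B|_T)
\]
is the residue of a global section of $\omega_X(T)\otimes M$.
\end{thm}

\begin{proof} Take a log resolution $\rho:X_1\to X$ of $B+\dv(f^\ast t)$, and let $T_1$ be the strict transform of $T$. Put $L=\omega_{X_1}\otimes\rho^\ast M(-\lfloor\rho^\ast B\rfloor)$. For small rational $\epsilon>0$, the divisor
\[
\Delta=\rho^\ast B-\lfloor\rho^\ast B\rfloor+\epsilon\dv(\rho^\ast f^\ast t)
\]
has coefficients in $[0,1)$, its support contains $T_1$, and $L\sim_\Q K_{X_1}+\Delta$. By Theorem \ref{ThmInj}, the map $H^1(X_1,L)\to H^1(X_1,L(T_1))$ is injective. Hence
\[
H^0(X_1,L(T_1))\to H^0(T_1,L(T_1)|_{T_1})=H^0(T,\omega_T\otimes M|_T\otimes\mathcal{J}(T,B|_T))
\]
is surjective. Finally, $\rho_\ast L(T_1)\subset\omega_X(T)\otimes M$, as this can be checked in codimension one on $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorPluri}] After shrinking, $S$ is affinoid, $\omega_S$ is trivial, and $s$ is the divisor of a function $t$.

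(i) Let $\sigma\in H^0(X_s,\omega_{X_s}^m)$ be nonzero, and assume that $\sigma^e$ extends to a section $\tau$ of $\omega_X^{me}$. Apply Theorem \ref{ThmExt} with
\[
T=X_s\ ,\quad M=\omega_X^{m-1}\ ,\quad B=\tfrac{m-1}{me}\dv(\tau)\ .
\]
As $B|_T\leq\dv(\sigma)$, the section $\sigma$ lies in the multiplier ideal, so it extends.

(ii) Take a nonzero section of $\omega_X^{m_0}$, and divide it by a power of $t$ to get a section $\tau$ with $\tau|_{X_s}\neq 0$. All plurigenera of $X_s$ are at most $1$. So for any $\sigma\in H^0(X_s,\omega_{X_s}^m)$, the power $\sigma^{m_0}$ is a scalar multiple of $\tau^m|_{X_s}$. By (i), $\sigma$ extends. Thus the $m$-th plurigenus of $X_s$ equals the rank of $f_\ast\omega_X^m$. This rank is also the $m$-th plurigenus of all but finitely many fibres.
\end{proof}

\section{Miscellany}\label{SecMisc}

We collect the general facts used above.

\smallskip
{\it Coherent cohomology.} Let $X$ be proper over an affinoid $Y$, and let $\mathcal{F}$ be coherent. By Kiehl, \cite{Kiehl}, the $\OO(Y)$-modules $H^i(X,\mathcal{F})$ are finitely generated, and their formation commutes with restriction to affinoid open subsets of $Y$. The completion of $H^i(X,\mathcal{F})$ at a maximal ideal $\mm$ is $\varprojlim_bH^i(X,\mathcal{F}/\mm^b\mathcal{F})$. For projective morphisms one has GAGA, \cite{Koepf}, and in particular Serre vanishing. On a quasicompact rigid space of dimension $e$, abelian sheaves for the analytic topology have no cohomology in degrees $>e$, by \cite{deJongvanderPut}, Proposition 2.5.8.

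\smallskip
{\it Resolution.} By Temkin, \cite{Temkin1}, \cite{Temkin2}, every reduced quasicompact rigid space has a projective resolution which is an isomorphism over its smooth locus. On a smooth quasicompact space $X$, any ideal with nowhere dense zero locus becomes the ideal of a divisor with simple normal crossing support after a sequence $\rho:X_1\to X$ of blow-ups in smooth centres lying over that locus. For such $\rho$, one has $R\rho_\ast\omega_{X_1}=\omega_X$, by the usual computation for one blow-up.

The pair $(X,\Delta)$ is log canonical if, locally, all coefficients of $\rho^\ast\Delta-K_{X_1/X}$ are at most $1$ on a log resolution. As in algebraic geometry, inequality \eqref{EqLog} shows that snc pairs are log canonical, and that the choice of resolution does not matter. For an snc pair, a prime divisor with coefficient exactly $1$ maps onto a stratum. Indeed, otherwise one could enlarge $\Delta$ near a general point of its image, keeping the pair snc and increasing this coefficient.

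\begin{prop}\label{PropBertini} Let $X$ be smooth and quasicompact, let $\Theta$ be a simple normal crossing divisor, and let $W$ be a finite-dimensional space of sections generating a line bundle. After a finite extension of $K$, some element of $W$ cuts out a smooth divisor which is transversal to all intersections of components of $\Theta$.
\end{prop}

\begin{proof} We use the generic smoothness theorem of Bhatt and Hansen, \cite{BhattHansen}: a quasicompact morphism from a smooth rigid space to a reduced rigid space in characteristic zero is smooth over a dense open subset of the target. Let $V$ be $X$ or one of the intersections. The incidence variety in $V\times\mathbb{P}(W)$ is a projective bundle over $V$, hence smooth. So it is smooth over a dense open subset of $\mathbb{P}(W)$. Any classical point in the intersection of these finitely many subsets will do.
\end{proof}

{\it Duality.} Let $V$ be proper and smooth of pure dimension $e$. Serre duality, \cite{vanderPut}, \cite{Beyer}, provides a trace map $t_V:H^e(V,\omega_V)\to K$ such that
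\[
H^i(V,L)\times H^{e-i}(V,\omega_V\otimes L^{-1})\to K
\]
is perfect for every line bundle $L$. The trace is compatible with local residues. This means that for a classical point $x$ and $c\in K(x)=\mathrm{Ext}^e(K(x),\omega_V)$, the resulting class $c[x]\in H^e(V,\omega_V)$ has trace $\mathrm{Tr}_{K(x)/K}(c)$. If $V$ is connected, then $\OO(V)\to K(x)$ is injective, so the classes $c[x]$ for any fixed $x$ span $H^e(V,\omega_V)$. We need the following version for divisors.

\begin{prop}\label{PropDuality} Let $X$ be smooth of pure dimension $d$, let $E=\sum E_a$ be a proper simple normal crossing divisor, and put $\omega_E=\omega_X(E)/\omega_X$.
\begin{enumerate}
\item[(i)] There is a unique map $t_E:H^{d-1}(E,\omega_E)\to K$ which restricts to $t_{E_a}$ for each $a$. For every line bundle $L$ on $E$, it gives a perfect pairing between $H^i(E,L)$ and $H^{d-1-i}(E,\omega_E\otimes L^{-1})$.
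\item[(ii)] Let $\pi:X'\to X$ be proper and generically finite of degree $N$, where $X'$ is smooth of pure dimension $d$ and each of its components dominates a component of $X$. Let $P\subset X'$ be a proper simple normal crossing divisor such that $\pi^\ast$ sends $\omega_X(E)$ into $\omega_{X'}(P)$. Then $t_P\circ\pi^\ast=Nt_E$.
\end{enumerate}
\end{prop}

\begin{proof} (i) Filter $\omega_E$ by the number of logarithmic factors. The graded pieces are the direct sums of the canonical sheaves of the $k$-fold intersections of the $E_a$, for $k\geq 1$. For reasons of dimension, we get an exact sequence
\[
\bigoplus_{a<b}H^{d-2}(\omega_{E_a\cap E_b})\to\bigoplus_aH^{d-1}(\omega_{E_a})\to H^{d-1}(\omega_E)\to 0\ .
\]
The two iterated residues along $E_a\cap E_b$ differ by a sign. So the first map sends $c[x]$ to the difference of the classes $c[x]$ on $E_a$ and on $E_b$, up to an overall sign. Hence $\sum_at_{E_a}$ descends to a map $t_E$.

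For perfectness, write $E=E'+T$ with $T$ a component. The sequences
\[
0\to\OO_{E'}(-T)\to\OO_E\to\OO_T\to 0\ ,\qquad 0\to\omega_T\to\omega_E\to\omega_{E'}(T)\to 0
\]
are paired with each other into $\omega_E$. Twist them by $L$ and $L^{-1}$, and apply induction and the five lemma.

(ii) It is enough to evaluate both sides on $c[x]$, where $x$ is a general classical point of some $E_a$. Near $x$, the morphism $\pi$ is finite flat of degree $N$, and $P$ agrees with the reduced preimage of $E$, which is \'etale over $E$. For a point $x'$ over $x$, let $e_{x'}$ be the multiplicity of $\pi^\ast E$ at $x'$. On residues, $\pi^\ast$ is $e_{x'}$ times the pullback of forms along $P\to E$. Hence
\[
t_P(\pi^\ast(c[x]))=\sum_{x'}e_{x'}[K(x'):K(x)]\,\mathrm{Tr}_{K(x)/K}(c)=Nt_E(c[x])\ .\qedhere
\]
\end{proof}

\end{document}
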